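\documentclass[10pt,a4paper]{amsart}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Invariant cycles and minimal classes on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(A,\theta)$ be a complex principally polarized abelian variety of dimension $g$, and let $p\leq g/2$ be a prime. We prove that no multiple prime to $p$ of the minimal class $\theta^{g-1}/(g-1)!$ extends, as an integral cohomology class, to a smooth compactification of the universal abelian variety of any level. We also prove that no such multiple is algebraic when $A$ is very general. For large $g$, the first statement has an analogue for every prime power.
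\end{abstract}

\maketitle

\section{Introduction}

For a family of projective varieties with smooth projective total space, Deligne's Invariant Cycle Theorem says that a rational cohomology class on a smooth fibre comes from the total space as soon as it is fixed by the monodromy \cite{Deligne}. The same is true for a degeneration over a disc \cite{Clemens}, or over a polydisc (\cite{BBD}, 6.2.9).

How much of this survives with integral coefficients? Arapura, Greer and Zhang \cite{AGZ} studied the problem for semistable families over a curve. They obtained a positive answer in degree $1$, and in degree $2$ when the fibre has trivial Albanese variety. They also found a counterexample among surfaces with $p_g=q=1$, and asked what happens for abelian varieties. On a principally polarized abelian variety $(A,\theta)$ of dimension $g$, the first classes to test are the minimal classes
$$
\gamma_c:=\theta^c/c!\in H^{2c}(A;\Z),
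$$
which are invariant in every family of principally polarized abelian varieties.

A related and much older problem asks which multiples of $\gamma_{g-1}$ are algebraic when $A$ is very general. The answer bounds from below the exponent of $A$ as a Prym-Tyurin variety \cite{Welters}. Jacobians show that $\gamma_{g-1}$ is algebraic for $g\leq 3$, and Prym varieties show that $2\gamma_{g-1}$ is algebraic for $g\leq 5$. Engel, de Gaay Fortman and Schreieder proved that an algebraic multiple has to be even for $g\geq 4$, and divisible by $6$ for $g\geq 6$ (\cite{EGFS}, \cite{EGFS2}). For each prime they reduce the question to one about regular matroids, which they settle for the primes $2$ and $3$ with the help of a computer. We are not aware of a corresponding result for any larger prime.

In this paper we show that every prime is an obstruction in both problems, and that every prime power is an obstruction in the first one. We call a projective morphism from a complex manifold onto a polydisc \emph{semistable} if it is smooth away from the coordinate hyperplanes, and the coordinates of the polydisc pull back, locally and up to units, to products of disjoint sets of local coordinates. For $n\geq 3$ we denote by $\Ac_g(n)$ the total space of the universal principally polarized abelian variety of dimension $g$ with symplectic level $n$ structure.

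\begin{theorem}\label{main}
Fix integers $1\leq c\leq g-1$, a prime $p$, and a power $N=p^r$ with $r\geq 1$. Assume that
$$
\text{either}\quad r=1,\ \ p\leq c,\ \ 2p\leq g,\qquad\text{or}\quad 2rN^2\leq c.
$$
Let $m$ be an integer not divisible by $N$. Then:

\smallskip
(a) there is a semistable family over a polydisc, whose general fibre is a principally polarized abelian variety of dimension $g$, such that $m\gamma_c$ is not the restriction of an integral class on the total space;

\smallskip
(b) for any $n\geq 3$ and any smooth projective compactification $Z$ of $\Ac_g(n)$, no class in $H^{2c}(Z;\Z)$ restricts to $m\gamma_c$ on a fibre of $\Ac_g(n)$;

\smallskip
(c) if $r=1$, the class $m\gamma_c$ is not algebraic on a very general principally polarized abelian variety of dimension $g$.
\end{theorem}

\noindent In particular, both the integral Invariant Cycle Theorem and the integral Hodge conjecture for curves fail for abelian varieties by a factor at least exponential in $g$ (compare with Corollary \ref{coro}). The range $p\leq c\leq g-1$ in (c) cannot be enlarged, since $c!\,\gamma_c$ and $\gamma_g$ are algebraic. For $c=g-1$ and $p=2,3$ the bound $g\geq 2p$ is sharp too. We do not determine the exact least multiple. Our degenerations depend on many parameters, so (a) says nothing about families over a disc, which are the setting of the question in \cite{AGZ}.

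The argument runs as follows. We use the degeneration attached to the complete graph on $g+1$ vertices by Mumford's construction \cite{Mumford}, in the form given in \cite{EGFS3}. Its total space is smooth, and its central fibre is a union of toric varieties. Integrating a class of the total space over the double loci, we get a weighted graph which is balanced at each vertex. A certain total weight of this graph, the flux, records the multiple of $\gamma_{g-1}$ induced on the general fibre (Proposition \ref{topflux}). Such graphs are a variant of the solutions in Albanese graphs introduced in \cite{EGFS}. The main new step is Theorem \ref{flux}, which says that the flux is divisible by $N$. For a prime we prove it by writing down a polynomial map over $\F_p$, and for a prime power by comparing flows along parallel paths. Parts (a) and (b) follow. For (c), and only there, we also need the theorem of \cite{EGFS} that produces a graph from an algebraic cycle (Theorem \ref{splitting}).

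\bigskip
\section{The flux of a balanced graph.}

\begin{notations}\label{not1}
(i) Let $K$ be the complete graph on a set $V$ of $g+1$ vertices, two of which are named $0$ and $\infty$. Orient its edges in any way such that $s_0:=(\infty,0)$ is an oriented edge, and let $S$ be the set of oriented edges. Put $\Lambda:=\Z^V/\Z(1,\dots,1)$. For $s=(v,v')\in S$ define $x_s\in\Lambda^\vee$ by $x_s(u):=u_v-u_{v'}$. These forms give an embedding $x:\Lambda\to\Z^S$. The forms $x_s$, for $s$ in a forest of $K$, are part of a basis of $\Lambda^\vee$. We write $\one_s$ for the standard basis of $\Z^S$.

\smallskip
(ii) A \emph{cycle} of $K$ with coefficients in a ring $B$ is an element $\xi\in B^S$ with $\sum_s\xi_sx_s=0$. We put $\xi_{(v',v)}:=-\xi_{(v,v')}$. For any $W\subseteq V$, the sum of the $\xi_{(v,v')}$ with $v\in W$ and $v'\notin W$ is zero. An integral cycle $C$ defines a linear form $\langle C,\cdot\rangle$ on $\Z^S/x(\Lambda)$.

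\smallskip
(iii) Let $R$ be $\Z$ or the localization $\Z_{(p)}$, and put $\Lambda_R:=\Lambda\otimes R$. A \emph{balanced graph} over $R$ is a finite oriented graph $G$ with the following data. Each edge $e$, going from $e^-$ to $e^+$, has a colour $s(e)\in S$, a weight $w_e\in R$ and a length $\ell_e\in R$. Each vertex $P$ has a position $a(P)\in R^S/x(\Lambda_R)$. We require that
\begin{equation}\label{position}
a(e^+)=a(e^-)+\ell_e\one_{s(e)}
\end{equation}
for every edge $e$, and that
\begin{equation}\label{balance}
\sum_{e^+=P}w_ex_{s(e)}=\sum_{e^-=P}w_ex_{s(e)}
\end{equation}
for every vertex $P$. The \emph{flux} of $G$ is
$$
\mu(G):=\sum_{s(e)=s_0}w_e\ell_e\in R.
$$
\end{notations}

This section is devoted to the following divisibility property.

\begin{theorem}\label{flux}
Let $G$ be a balanced graph over $R$.

\smallskip
(a) If $g\geq 2p$, then $\mu(G)\in pR$.

\smallskip
(b) If $R=\Z$, $N=p^r$ and $g>2rN^2$, then $N$ divides $\mu(G)$.
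\end{theorem}

\medskip
{\it The case of a prime}.
\smallskip

The next lemma rests on the $p$-th elementary symmetric polynomial in $2p-1$ variables. The binomial congruences we use are familiar from proofs of the Erd\H{o}s-Ginzburg-Ziv Theorem (see \cite{AD}).

\begin{lemma}\label{phi}
Assume $g\geq 2p$. There is a map $\varphi:\F_p^S\to\Lambda/p\Lambda$, invariant under translation by $x(\Lambda)$, such that for all $a\in\F_p^S$ and $\ell\in\F_p$ one has
\begin{equation}\label{diff}
x_s\bigl(\varphi(a+\ell\one_s)-\varphi(a)\bigr)=
\begin{cases}\ell&\text{if } s=s_0,\\ 0&\text{if } s\neq s_0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Regard $a$ as an alternating matrix $(a_{vv'})$ indexed by $V$. For distinct vertices put
$$
[v,v',v'']:=a_{vv'}+a_{v'v''}+a_{v''v}.
$$
These functions are invariant under $x(\Lambda)$. Choose $I\subseteq V\setminus\{0,\infty\}$ with $2p-1$ elements. For $i\in I$ and $J\subseteq I$ put
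$$
z_i:=[\infty,0,i],\qquad z_J:=\prod_{j\in J}z_j,\qquad
\sigma_k:=\sum_{|J|=k}z_J.
$$
If $|J|=p-1$, the set $I\setminus J$ has $p$ elements. Hence there is an alternating matrix $(\epsilon^J_{ik})$ over $\F_p$, indexed by $I\setminus J$, such that
\begin{equation}\label{rows}
\sum_{k}\epsilon^J_{ik}=1\qquad\text{for all } i\in I\setminus J.
\end{equation}
Indeed, fix $j\in I\setminus J$, put $\epsilon^J_{ij}=1=-\epsilon^J_{ji}$ for $i\neq j$, and let the other entries vanish. The sum of the row of $j$ is $-(p-1)=1$.

We define $\varphi$ through its components $\varphi_v$, $v\in V$. Put
$$
\varphi_\infty:=\sigma_p,\qquad
\varphi_i:=\sum_{\substack{J\subseteq I\setminus\{i\}\\ |J|=p-1}}\ \
\sum_{k\in I\setminus(J\cup\{i\})}\epsilon^J_{ik}\,z_J\,[i,\infty,k]\quad(i\in I),
$$
and $\varphi_v:=0$ for all the other vertices, including $v=0$. This map is invariant under $x(\Lambda)$. It suffices to check (\ref{diff}) for $\ell=1$. So, for each edge $\{v,v'\}$, we compute the variation of $\varphi_v-\varphi_{v'}$ when the corresponding entry of $a$ increases by $1$. If one of the two vertices is outside $I\cup\{0,\infty\}$, this entry does not occur in $\varphi$. Four cases remain.

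\smallskip
1) The entry $a_{0i}$, $i\in I$, occurs neither in $\varphi_0$ nor in $\varphi_i$.

\smallskip
2) Increase $a_{i\infty}$, $i\in I$. Then $z_i$ and all the $[i,\infty,k]$ increase by $1$, and the $z_j$ with $j\neq i$ do not change. By (\ref{rows}), both $\varphi_\infty$ and $\varphi_i$ increase by the sum of the $z_J$ with $|J|=p-1$ and $i\notin J$.

\smallskip
3) Increase $a_{ki}$, with $i,k\in I$. No $z_j$ changes, $[i,\infty,k]$ increases by $1$, and $[k,\infty,i]$ decreases by $1$. Since $\epsilon^J_{ki}=-\epsilon^J_{ik}$, both $\varphi_i$ and $\varphi_k$ increase by the sum of the $\epsilon^J_{ik}z_J$ with $|J|=p-1$ and $i,k\notin J$.

\smallskip
4) Increase $a_{\infty0}$. Then every $z_i$ increases by $1$, and $\sigma_p$ becomes
$$
\sum_{k=0}^{p}\binom{2p-1-k}{p-1}\sigma_k.
$$
By Lucas' Theorem the coefficient is $0$ modulo $p$ for $0<k<p$, and $1$ for $k=0,p$. Hence $\varphi_\infty-\varphi_0$ increases by $1$.
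\end{proof}

\begin{proof}[Proof of Theorem \ref{flux}, (a)]
Reducing modulo $p$, we may regard $\varphi$ as a function on $R^S/x(\Lambda_R)$. Evaluate (\ref{balance}) on $\varphi(a(P))$ and sum over all the vertices $P$. By (\ref{position}) and (\ref{diff}) we get, in $\F_p$,
$$
0=\sum_e w_e\,x_{s(e)}\bigl(\varphi(a(e^+))-\varphi(a(e^-))\bigr)
=\sum_{s(e)=s_0}w_e\ell_e=\mu(G).
$$
\end{proof}

\medskip
{\it The case of a prime power}.
\smallskip

Let $G$ be a balanced graph over $\Z$. Let $B$ be a ring of Laurent polynomials over $\Z$, and let $\chi$ be a homomorphism from $\Z^S/x(\Lambda)$ to the group of monomials of $B$. Put
$$
\xi_s(\chi):=\sum_{s(e)=s}w_e\bigl(\chi(a(e^+))-\chi(a(e^-))\bigr)\in B.
$$
Multiplying (\ref{balance}) by $\chi(a(P))$ and summing over $P$, we see that $\xi(\chi)$ is a cycle of $K$. By (\ref{position}) we may write
\begin{equation}\label{factor}
\xi_s(\chi)=(\chi(\one_s)-1)\,f_s,\qquad f_s\in B,\qquad f_{s_0}(1,\dots,1)=\mu(G).
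\end{equation}
In particular $\xi_s(\chi)=0$ whenever $\chi(\one_s)=1$. The formation of $\xi(\chi)$ commutes with replacing a variable by $1$, or by another variable.

\begin{proof}[Proof of Theorem \ref{flux}, (b)]
Put $L:=rN$. Since $|V|\geq 2LN+2$, the graph $K$ contains $N$ paths
$$
0=v^i_0,\ v^i_1,\ \dots,\ v^i_L,\ \bar v^i_L,\ \dots,\ \bar v^i_1,\ \bar v^i_0=\infty
\qquad(1\leq i\leq N)
$$
whose $2LN$ interior vertices are all distinct. Let $s_i:=(v^i_L,\bar v^i_L)$ be the middle edge of the $i$-th path, and let $C_i$ be the cycle obtained closing this path with $s_0$. Put $C:=C_1+\dots+C_N$, $B:=\Z[X^{\pm1}]$ and $\chi:=X^{\langle C,\cdot\rangle}$. The cycle $\xi(\chi)$ is supported on the union of the $C_i$. So it is equal to $\sum_i\xi_{s_i}(\chi)\,C_i$, and (\ref{factor}) gives
\begin{equation}\label{total}
\sum_{i=1}^N\xi_{s_i}(\chi)=\xi_{s_0}(\chi)=(X^N-1)f,\qquad f(1)=\mu(G).
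\end{equation}
We claim that
\begin{equation}\label{equal}
\xi_{s_i}(\chi)\equiv\xi_{s_1}(\chi)\mod (X-1)^{L+1}.
\end{equation}

Fix $i\neq 1$, and consider the following cycles, each given by listing its vertices in cyclic order:
\begin{align*}
Q_0&:=(v^1_L,\ \bar v^1_L,\ v^i_L,\ \bar v^i_L),\\
Q_j&:=(v^1_{j-1},\ v^1_j,\ \bar v^i_j,\ \bar v^i_{j-1})\qquad(1\leq j\leq L),\\
Q&:=(v^i_0,\ \dots,\ v^i_L,\ \bar v^1_L,\ \dots,\ \bar v^1_0).
\end{align*}
One has $Q+Q_0+\dots+Q_L=C_1+C_i$. Put $C':=Q+\sum_{k\neq 1,i}C_k$, introduce new variables $X_0,\dots,X_L$, and set
$$
\chi':=X^{\langle C',\cdot\rangle}\prod_{j=0}^LX_j^{\langle Q_j,\cdot\rangle},
\qquad
\delta:=\xi_{s_1}(\chi')-\xi_{s_i}(\chi').
$$
Among $C',Q_0,\dots,Q_L$, only $Q_0$ contains $s_1$ or $s_i$. Hence $\delta$ vanishes for $X_0=1$. Next put $X_j=1$ for some $j\geq1$, and let
$$
W:=\{v^1_k,\ \bar v^i_k\ :\ j\leq k\leq L\}.
$$
The cycles $C',Q_1,\dots,Q_{j-1}$ do not meet $W$, while $Q_{j+1},\dots,Q_L$ have all their vertices in $W$. The cycle $Q_0$ leaves $W$ through $s_1$ and enters it through $s_i$. So the specialized cycle $\xi(\chi')$ vanishes on all the other edges joining $W$ to its complement. By Notations \ref{not1}, (ii), it follows that $\delta$ vanishes for $X_j=1$. Therefore $\delta$ is divisible by $\prod_{j=0}^L(X_j-1)$. Replacing every $X_j$ with $X$ turns $\chi'$ into $\chi$, and proves (\ref{equal}).

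Now we work in $(\Z/N)[X^{\pm1}]$. By (\ref{total}) and (\ref{equal}), the element $(X^N-1)f$ is divisible by $(X-1)^{L+1}$. On the other hand $(X-1)^N\equiv X^N-1$ modulo $p$. Taking $r$-th powers, we see that $(X-1)^L$ is a multiple of $X^N-1$ in our ring. Hence $(X-1)^Lf$ is divisible by $(X-1)^{L+1}$. Since $X-1$ is not a zero divisor, $f(1)=0$ in $\Z/N$.
\end{proof}

\bigskip
\section{The proof of Theorem \ref{main}.}

\begin{notations}\label{not2}
(i) Keep Notations \ref{not1}, with $g\geq 2$, and fix a positive multiple $d$ of $8$. Let $\Delta$ be the unit disc, and put $T:=\Lambda^\vee\otimes\C^*$. We write $\zeta^u$ for the character of $T$ given by $u\in\Lambda$. For $t\in(\Delta^*)^S$ and $u\in\Lambda$ set
$$
q_t(u):=\prod_{s\in S}x_s\otimes t_s^{\,d\,x_s(u)}\in T,\qquad A_t:=T/q_t(\Lambda).
$$
This is the principally polarized abelian variety with period matrix
\begin{equation}\label{period}
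\tau=\frac{d}{2\pi i}\sum_{s\in S}(\log t_s)\,x_s\otimes x_s.
\end{equation}
When all the $t_s$ are real and positive, $q_t$ extends to $\Lambda_\R$, and identifies $A_t$ with $(\Lambda^\vee\otimes S^1)\times(\Lambda_\R/\Lambda)$. Then $\theta$ is the standard symplectic form on $H_1(A_t;\Z)=\Lambda^\vee\oplus\Lambda$.

\smallskip
(ii) Choose rational numbers $\eta_s$, $s\in S$, such that no non-empty sum $\sum\pm\eta_s$ with distinct indices is an integer. Put $h_s(y):=d\,x_s(y)-\eta_s$, and consider in $\Lambda_\R$ the arrangement of hyperplanes
$$
H_{s,k}:=\{h_s=k\},\qquad s\in S,\quad k\in\Z.
$$
By the choice of the $\eta_s$, the colours $s$ of the hyperplanes through any point form a forest of $K$. The chambers are bounded polytopes, and $\Lambda$ acts freely on chambers and on their facets, with finitely many orbits.

\smallskip
(iii) Put $\rho_{s,k}:=(k\,x_s,\one_s)\in\Lambda^\vee\oplus\Z^S$. For $y\in\Lambda_\R$ let $\sigma(y)$ be the cone spanned by the $\rho_{s,k}$ with $k\leq h_s(y)\leq k+1$. A point $(\lambda,b)$, with all $b_s\geq0$, lies in $\sigma(y)$ exactly when $y$ is a minimum point of the convex function
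$$
y'\longmapsto\frac1d\sum_s b_s\int_0^{h_s(y')}\lfloor \omega\rfloor\,d\omega\ -\ \lambda(y').
$$
So the cones $\sigma(y)$ and their faces form a fan, which is regular by (ii). The corresponding smooth toric variety contains $T\times(\C^*)^S$ and maps to $\C^S$. In the chart of $\sigma(y)$, the function $t_s$ is a product of two coordinates if $h_s(y)\in\Z$, and is a coordinate otherwise. Let $\widetilde Y$ be the preimage of $\Delta^S$.

\smallskip
(iv) The action of $u\in\Lambda$ by multiplication by $q_t(u)$ extends to $\widetilde Y$, and sends $\sigma(y)$ to $\sigma(y+u)$. This action is free and properly discontinuous, and the quotient $Y=Y_g:=\widetilde Y/\Lambda$ is projective over $\Delta^S$ (\cite{Mumford}, \cite{FC}; this is one of the shifted matroidal degenerations of \cite{EGFS3}). Thus $Y\to\Delta^S$ is semistable. Its restriction $Y^*$ to $(\Delta^*)^S$ is the family of the $A_t$.
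\end{notations}

\begin{proposition}\label{topflux}
Assume that $\alpha\in H^{2g-2}(Y;\Z)$ restricts to $m\gamma_{g-1}$ on the fibres $A_t$. Then there is a balanced graph over $\Z$ with flux $\pm m$.
\end{proposition}

\begin{proof}
We also write $\alpha$ for its pull-back to $\widetilde Y$. A chamber $P$ determines a cone $\sigma(y)$, with $y$ in its interior. The closure $Y_P$ of the corresponding orbit is a component of the central fibre of $\widetilde Y$. It is a smooth complete toric variety with torus $T$, and its toric divisors $D_F$ correspond to the facets $F$ of $P$. If $F\subset H_{s,k}$, the primitive ray of $D_F$ in the fan of $Y_P$ is $x_s$ when $h_s\leq k$ on $P$, and $-x_s$ when $h_s\geq k$ on $P$.

Let $G$ be the graph whose vertices and edges are the $\Lambda$-orbits of chambers and of facets. The edge $e$ given by a facet $F\subset H_{s,k}$ has colour $s$, and is oriented in the direction in which $h_s$ increases. Put
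$$
w_e:=\int_{D_F}\alpha,\qquad
\ell_e:=\begin{cases}1&\text{if } d\mid k,\\ 0&\text{otherwise,}\end{cases}
\qquad
a(P):=\bigl(\lfloor h_s(y)/d\rfloor\bigr)_{s\in S},
$$
where $y$ is an interior point of $P$. Since $a(P+u)=a(P)+x(u)$, positions are well defined in $\Z^S/x(\Lambda)$, and (\ref{position}) holds. The divisor of $\zeta^u$ is homologous to zero on $Y_P$, and integrating $\alpha$ on it gives (\ref{balance}) evaluated at $u$. So $G$ is balanced.

Put $\Lambda_0:=\ker x_{s_0}$. The hyperplanes $H_{s_0,k}$ with $d\mid k$ form a single $\Lambda$-orbit, with stabilizer $\Lambda_0$. Therefore
\begin{equation}\label{sumF}
\mu(G)=\sum_F\int_{D_F}\alpha,
\end{equation}
where $F$ runs over the facets contained in $H_{s_0,0}$, modulo $\Lambda_0$.

Let $\sigma_0$ be the cone spanned by $\rho_{s_0,-1}$ and $\rho_{s_0,0}$, and let $\widetilde\Sigma\subset\widetilde Y$ be the trace of the corresponding orbit closure. Its distinct $\Lambda$-translates are disjoint and locally finite. Hence $\Sigma:=\widetilde\Sigma/\Lambda_0$ is a closed submanifold of $Y$, lying over $t_{s_0}=0$. By the local equations in Notations \ref{not2}, (iii), the proper map $\Sigma\to\Delta^{S\setminus\{s_0\}}$ is flat, with reduced fibres of dimension $g-1$. All these fibres are homologous in $\Sigma$, and the central one is the sum of the images of the divisors $D_F$ in (\ref{sumF}). Fix real numbers $0<t_s<1$ for $s\neq s_0$, and let $\Sigma'$ be the corresponding fibre. We have shown that
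\begin{equation}\label{sigma}
\mu(G)=\int_{\Sigma'}\alpha.
\end{equation}

Now we move $\Sigma'$ into a smooth fibre of $Y$. Choose $u_0\in\Lambda$ with $x_{s_0}(u_0)=1$, and identify $\Lambda_0^\vee$ with the annihilator of $u_0$ in $\Lambda^\vee$. Put $T_0:=\mathrm{Hom}(\Lambda_0,\C^*)$. Over the fixed values $t_s$, the chart of $\sigma_0$ is $\C^2\times T_0$, where the coordinates of $\C^2$ are $\zeta^{-u_0}$ and $t_{s_0}\zeta^{u_0}$. For $y\in\Lambda_0\otimes\R$ the element $q(y):=q_t(y)$ does not depend on $t_{s_0}$, and $\Sigma'$ is the quotient of $\{0\}\times T_0$ by $q(\Lambda_0)$. Consider the real torus
$$
M:=(\Lambda_0^\vee\otimes S^1)\times\bigl((\Lambda_0\otimes\R)/\Lambda_0\bigr).
$$
For $0\leq\varepsilon<1$ the formula
$$
(b,y)\longmapsto
\bigl(\varepsilon\,\zeta^{-u_0}(q(y)),\ \varepsilon\,\zeta^{u_0}(q(y)),\
b\cdot q(y)|_{\Lambda_0}\bigr)\in\C^2\times T_0
$$
is $\Lambda_0$-equivariant, so it defines a homotopy of maps $j_\varepsilon:M\to Y$. The form $-\sum_{s\neq s_0}(\log t_s)\,x_s^2$ is positive definite on $\Lambda_0$, hence $j_0$ is a homeomorphism onto $\Sigma'$. For $\varepsilon>0$, the map $j_\varepsilon$ embeds $M$ in the fibre $A_t$ with $t_{s_0}=\varepsilon^2$, as a translate of the subtorus with first homology $\Lambda_0^\vee\oplus\Lambda_0$. On this lattice $\theta$ is unimodular, so $\int_Mj_\varepsilon^*\gamma_{g-1}=\pm1$. By (\ref{sigma}) we conclude that $\mu(G)=\pm m$.
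\end{proof}

\begin{lemma}\label{extend}
(a) There is a class in $H^2(Y;\Z)$ restricting to $\theta$ on every $A_t$.

\smallskip
(b) There is a holomorphic map $h:Y^*\to\Ac_g(d)$, sending each $(A_t,\theta)$ isomorphically onto a fibre, with the following property. For any morphism $\psi$ from $\Ac_g(d)$ to a projective variety $Z$, and any $\beta\in H^k(Z;\Z)$, the class $(\psi\circ h)^*\beta$ extends to $Y$.
\end{lemma}

\begin{proof}
By (\ref{period}), Riemann's theta function pulls back to the convergent Laurent series
$$
\sum_{u\in\Lambda}\zeta^u\prod_st_s^{\,d\,x_s(u)^2/2}
$$
on $T\times(\Delta^*)^S$. The order of the term of index $u$ along the divisor of $\rho_{s,k}$ is $k\,x_s(u)+d\,x_s(u)^2/2$, which is bounded below as $u$ varies. So the series is meromorphic on $\widetilde Y$. Hence the closure in $Y$ of the theta divisor of $Y^*$ is a divisor, and this proves (a).

The monodromy changes $\tau$ by multiples of the matrices $d\,x_s\otimes x_s$. So $Y^*$ carries a level $d$ structure, which gives $h$. The $x_s\otimes x_s$ form a basis of the symmetric matrices, hence $h$ has open image. Let $z$ be the linear coordinate on the fibres, and consider the theta series $\vartheta_\kappa(\tau,2z)$ and $\vartheta_\kappa(\tau,0)$ with half-integral characteristic $\kappa$. Since $8\mid d$, the ratios of two series of the same kind are rational functions on $\Ac_g(d)$, and the function field of $\Ac_g(d)$ is algebraic over the field they generate (\cite{Igusa}, Chapters III and V). As before, these series pull back to Laurent series with integral exponents, which are meromorphic on $\widetilde Y$.

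It follows that any rational function on $\Ac_g(d)$ pulls back to a meromorphic function on $Y^*$ which is algebraic over the field of meromorphic functions of $Y$. Locally on $Y$, its product with a suitable non-zero holomorphic function satisfies a monic equation with holomorphic coefficients, so it is bounded. By the Riemann Extension Theorem our function is meromorphic on $Y$. Therefore the closure $\Gamma\subset Y\times Z$ of the graph of $\psi\circ h$ is analytic. It is proper over $Y$, and maps isomorphically over $Y^*$. Cap the pull-back of $\beta$ with the fundamental class of $\Gamma$ in Borel-Moore homology, push the result forward to $Y$, and apply Poincar\'e duality on the manifold $Y$. This is the required extension.
\end{proof}

For algebraic cycles we use the following result. It is the case of the graphic matroid of $K$ in (\cite{EGFS}, Theorem 1.8), where the conclusion is called a quadratic $\Z_{(p)}$-splitting in a cographic matroid. There the hypothesis is needed only for a very general fibre of a family attached to the matroid.

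\begin{theorem}[Engel, de Gaay Fortman, Schreieder]\label{splitting}
Put $R:=\Z_{(p)}$. Assume that, for some $m$ prime to $p$, the class $m\gamma_{g-1}$ is algebraic on every principally polarized abelian variety of dimension $g$. Then there are an integer $D\geq1$, a finite oriented graph $G$ with a partition $\bigsqcup_{s\in S}E_s$ of its edges, an injective linear map $\iota:\Lambda_R\to H_1(G;R)$, and a decomposition
$$
H_1(G;R)=\iota(\Lambda_R)\oplus U,
$$
with the following property. For every $s\in S$ the two summands are orthogonal for the form $\langle z,z'\rangle_s:=\sum_{e\in E_s}z_ez'_e$, and $\langle\iota u,\iota u\rangle_s=D\,x_s(u)^2$ for all $u\in\Lambda_R$.
\end{theorem}

The next lemma is a version of the passage to Albanese graphs, and of the reduction of their level, in \cite{EGFS}. We give a direct proof.

\begin{lemma}\label{algflux}
The graph $G$ in Theorem \ref{splitting} has a structure of balanced graph over $\Z_{(p)}$ with flux $1$.
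\end{lemma}

\begin{proof}
Give colour $s$ to the edges in $E_s$. If $x_s(u)=0$, then $\sum_{e\in E_s}(\iota u)_e^2=0$, and all the terms vanish because $R\subset\R$. So there are weights $w_e\in R$ with $(\iota u)_e=w_ex_{s(e)}(u)$ for all $u$. Since every $\iota u$ is a cycle of $G$, these weights satisfy (\ref{balance}).

Let $\pi:H_1(G;R)\to\Lambda_R$ be the projection with kernel $U$. Pairing $z\in H_1(G;R)$ with $\iota u$, where $x_s(u)=1$, we get
\begin{equation}\label{periods}
\sum_{e\in E_s}w_ez_e=D\,x_s(\pi z).
\end{equation}
Thus the $R^S$-valued cochain $e\mapsto w_e\one_{s(e)}$ has its periods in $D\,x(\Lambda_R)$. Integrating it on each connected component, we obtain a map $b$ from the vertices of $G$ to $R^S/D\,x(\Lambda_R)$ with $b(e^+)=b(e^-)+w_e\one_{s(e)}$.

Choose representatives for $R/DR$. For each vertex $P$ let $b'(P)\in R^S$ be the vector of the representatives of the coordinates of $b(P)$. Put
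$$
a(P):=\frac{b(P)-b'(P)}{D}\in R^S/x(\Lambda_R),\qquad
\ell_e:=\frac{w_e-b'(e^+)_{s(e)}+b'(e^-)_{s(e)}}{D}\in R.
$$
For $s\neq s(e)$ one has $b'(e^+)_s=b'(e^-)_s$, so (\ref{position}) holds. For the same reason, the cochain equal to $w_e-D\ell_e$ on $E_{s_0}$ and to zero elsewhere is the coboundary of $P\mapsto b'(P)_{s_0}$. Evaluate it on $z=\iota u_0$, where $x_{s_0}(u_0)=1$. By (\ref{periods}) we get $D-D\mu(G)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under the first assumption put $g':=\max\{2p,c+1\}$, and otherwise put $g':=c+1$. Then $g'\leq g$. Moreover, either $N=p$ and $g'\geq 2p$, or $g'>2rN^2$, so Theorem \ref{flux} applies in dimension $g'$. In this dimension we have
\begin{equation}\label{multiply}
\theta^{g'-1-c}\cdot m\gamma_c=m'\gamma_{g'-1},\qquad m':=m\,\frac{(g'-1)!}{c!}.
\end{equation}
The factor $(g'-1)!/c!$ is either $1$, or a product of integers strictly between $p$ and $2p$. Hence $N$ does not divide $m'$. Fix a principally polarized abelian variety $A''$ of dimension $g-g'$.

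\smallskip
(a) We claim that, for any admissible $d$, no class in $H^{2c}(Y_{g'};\Z)$ restricts to $m\gamma_c$. Otherwise, by Lemma \ref{extend}, (a), and (\ref{multiply}), some integral class on $Y_{g'}$ would restrict to $m'\gamma_{g'-1}$. Proposition \ref{topflux} would then give a balanced graph with flux $\pm m'$, against Theorem \ref{flux}. The class $\gamma_c$ of $A_t\times A''$ restricts to the class $\gamma_c$ of $A_t\times\{0\}$. So the semistable family $Y_{g'}\times A''$ has the required property.

\smallskip
(b) Suppose that $\beta\in H^{2c}(Z;\Z)$ restricts to $m\gamma_c$ on one fibre. Then it does so on all the fibres, because the base is connected. Take $d=8n$, and choose a level $n$ structure on $A''$. Sending a point $z$ of an abelian variety $A'$ to the point $(z,0)$ of $A'\times A''$ defines a morphism
$$
\psi:\Ac_{g'}(d)\to\Ac_g(n)\subset Z.
$$
By Lemma \ref{extend}, (b), the class $(\psi\circ h)^*\beta$ extends to $Y_{g'}$. It restricts to $m\gamma_c$ on $A_t$, which contradicts the claim in the proof of (a).

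\smallskip
(c) Suppose that $m\gamma_c$ is algebraic on a very general principally polarized abelian variety of dimension $g$. By specialization of cycles it is algebraic on all of them. In particular it is algebraic on $A'\times A''$, for any principally polarized $A'$ of dimension $g'$. Restricting to $A'\times\{0\}$ and using (\ref{multiply}), we find that $m'\gamma_{g'-1}$ is algebraic on every such $A'$. Since $N=p$, the integer $m'$ is prime to $p$. Theorem \ref{splitting} and Lemma \ref{algflux} then give a balanced graph over $\Z_{(p)}$ with flux $1$. As $g'\geq2p$, this is excluded by Theorem \ref{flux}, (a).
\end{proof}

\begin{corollary}\label{coro}
Let $A$ be a very general principally polarized abelian variety of dimension $g\geq2$. The group of integral Hodge classes of degree $2g-2$ on $A$, modulo the algebraic ones, is cyclic of order divisible by
$$
\prod_{p\leq g/2}p=e^{(1/2+o(1))g},
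$$
where $p$ runs over the primes. The same number divides the exponent of any presentation of $A$ as a Prym-Tyurin variety.
\end{corollary}

\begin{proof}
The integral Hodge classes of degree $2g-2$ on $A$ are the multiples of $\gamma_{g-1}$ (\cite{BL}, 17.4). If $A$ is a Prym-Tyurin variety of exponent $m$, then $m\gamma_{g-1}$ is algebraic (\cite{Welters}; \cite{BL}, 12.2). So both divisibilities follow from Theorem \ref{main}, (c), with $c=g-1$. The estimate for the product is the Prime Number Theorem.
\end{proof}

\end{document}
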